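# The $L^p$ range of the Bergman projection on Reinhardt domains and their successors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Bergman projection of a successor domain in the sense of Huo is bounded on $L^p$ if and only if that of the initial domain is. No smoothness, pseudoconvexity or kernel estimate is assumed. We then characterize the bounded pseudoconvex complete Reinhardt domains whose Bergman projection is bounded for some $p\ne2$. Such a projection is always bounded for $3/2\le p\le3$, and in $\mathbb C^2$ for $1<p<\infty$. The interval $[3/2,3]$ is the largest one valid in all dimensions. As applications we obtain a smooth bounded pseudoconvex domain in $\mathbb C^2$, and one of finite type in $\mathbb C^3$, whose Bergman projections are bounded only on $L^2$.

## 1. Introduction

Let $P_\Omega$ be the Bergman projection of a bounded domain $\Omega\subset\mathbb C^n$, and let $\|P_\Omega\|_p\le\infty$ be its norm on $L^p(\Omega)$. The set
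$$I(\Omega)=\{p\in(1,\infty):\|P_\Omega\|_p<\infty\}$$
is an interval containing $2$ and invariant under $p\mapsto p'=p/(p-1)$. We write $\mathbb N=\{1,2,\dots\}$, $\mathbb N_0=\mathbb N\cup\{0\}$ and $\mathbf 1=(1,\dots,1)$.

Let $\Omega$ be complete Reinhardt, $k\ge1$ and $\alpha\in[0,\infty)^n\setminus\{0\}$. The *successor* of $\Omega$ is
$$U^\alpha(\Omega)=\Big\{(z,w)\in\mathbb C^n\times\mathbb B^k:\big((1-|w|^2)^{-\alpha_j/2}z_j\big)_{j=1}^n\in\Omega\Big\}.$$

### Previous results

Huo [13, Theorem 1.2] proved that $I(U^\alpha(\Omega))=(1,\infty)$ when all $\alpha_j>0$, $\Omega$ is smooth with defining function $\rho$, and
$$\int_\Omega|D_z^\beta K_\Omega(z,\zeta)|\,(-\rho(\zeta))^{-\epsilon}\,dV(\zeta)\lesssim(-\rho(z))^{-\epsilon-|\beta|}\tag{1}$$
for all $|\beta|\le k$ and all small $\epsilon>0$. I know of no later strengthening of this theorem.

The equality $I(\Omega)=(1,\infty)$ is known for strongly pseudoconvex domains [14, 20]. It is also known for pseudoconvex domains of finite type that lie in $\mathbb C^2$ [16, 18], are convex [17], or have locally diagonalizable Levi form [9]. The range is known exactly for monomial polyhedra [6].

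In the negative direction, Barrett [2] found smooth non-pseudoconvex domains with irregular projection. Barrett and Şahutoğlu [3] found smooth bounded pseudoconvex domains in $\mathbb C^n$, $n\ge3$, whose projections are unbounded outside an interval around $2$. Non-smooth pseudoconvex Reinhardt domains with $I(\Omega)=\{2\}$ are due to Zeytuncu [21] and to Edholm and McNeal [11]. Zeytuncu's survey [22] asks whether $I(\Omega)\ne\{2\}$ for every smooth bounded pseudoconvex domain. See [8] for a recent overview.

For radial weights on the disc, the characterization problem was posed by Dostanić [10], studied by Peláez and Rättyä [19], and recently solved by Li and Wang [15].

### New results

**Theorem A.** Let $\Omega$ be any bounded complete Reinhardt domain and let $1<p<\infty$. Then
$$C^{-1}\|P_\Omega\|_p\le\|P_{U^\alpha(\Omega)}\|_p\le C\|P_\Omega\|_p,\qquad C=C(\alpha,k,p).$$
In particular, $I(U^\alpha(\Omega))=I(\Omega)$.

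The case $\beta=0$ of (1) gives $I(\Omega)=(1,\infty)$ by Schur's test, so Theorem A contains Huo's theorem. It replaces his hypotheses by a necessary and sufficient one, for each $p$ separately. Since zero weights are allowed, it also covers the iterated successors in the closing remark of [13].

The next theorem decides which pseudoconvex initial domains have a nontrivial range. Put
$$M_m=\sup_\Omega|z^m|,\qquad \Theta(\Omega)=\sup_{m\in\mathbb N_0^n}\frac{M_m\,M_{m+2\cdot\mathbf 1}}{M_{m+\mathbf 1}^2}.$$

**Theorem B.** For a bounded pseudoconvex complete Reinhardt domain $\Omega\subset\mathbb C^n$, the following are equivalent:

- (a) $I(\Omega)\ne\{2\}$;
- (b) $\Theta(\Omega)<\infty$;
- (c) $I(\Omega)\supset[3/2,3]$.

If $n=2$, they are also equivalent to

- (d) $I(\Omega)=(1,\infty)$.

Theorems A and B thus determine the range for every successor of every pseudoconvex initial domain in $\mathbb C^2$.

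**Corollary C.** Every bounded convex Reinhardt domain $\Omega\subset\mathbb C^n$ has $\Theta(\Omega)\le4^n$. Hence the projections of $\Omega$ and of all its successors are bounded for $3/2\le p\le3$, and for $1<p<\infty$ if $n=2$.

**Theorem D.**

1. The pseudoconvex domain
$$\{z\in\mathbb C^3:|z_1|^8+|z_2|^8+|z_1|^2|z_2|^4+|z_3|^2<1\}$$
has $I=\{2\}$. It is bounded with smooth real-analytic boundary, hence of finite type.
2. There is a smooth bounded pseudoconvex complete Reinhardt domain in $\mathbb C^2$, strongly pseudoconvex off one circle, with $I=\{2\}$.
3. For every $n\ge3$ there is a smooth bounded convex Reinhardt domain in $\mathbb C^n$ whose projection is unbounded for $p\ge3+\frac4{n-2}$.

Parts 1 and 2 answer the question in [22] negatively. Part 3 shows that $[3/2,3]$ is the largest dimension-free interval in Theorem B and Corollary C, and that (b) does not imply (d) for any $n\ge3$. For $n\geq3$ and $\Theta<\infty$, I do not determine $I(\Omega)$ outside $[3/2,3]$.

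**Sources of ideas.** Testing on a single monomial frequency goes back to [10, 21]. Interpolation of mixed norms comes from the work on light cones in [5]. The partition of unity in Section 5 is the standard one for a slowly varying metric [12, §1.4]. Lemma 3 adapts the Fejér–Riesz contour proof of Hilbert's inequality. A closely related Hilbert inequality for convex sets appears in [1].

## 2. Proof of Theorem A

Write $U=U^\alpha(\Omega)$, $A=\sum\alpha_j$, and $S_\zeta z=(e^{-\alpha_j\zeta}z_j)_j$ for $\zeta\in\mathbb C$. The function
$$\delta(z)=\sup\{t\in\mathbb R:S_{-t}z\in\Omega\}$$
is lower semicontinuous and torus-invariant, and $\delta(S_tz)=\delta(z)+t$. Also $\Omega=\{\delta>0\}$, and $\{\delta=+\infty\}$ is a null set. So almost every $z\in\Omega$ is uniquely $S_\delta\omega$ with $\delta>0$ and $\omega\in\Sigma=\{\delta=0\}$. In these coordinates
$$dV=e^{-2A\delta}\,d\delta\,d\nu(\omega),\qquad \nu(E)=2A\operatorname{vol}\{S_t\omega:t>0,\ \omega\in E\}.$$

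The measure $\nu$ is torus-invariant. For $f$ holomorphic on $\Omega$ and $\operatorname{Re}\zeta>0$, the norm $\|f\circ S_\zeta\|_{L^p(\nu)}$ therefore depends only on $\operatorname{Re}\zeta$. Call it $N_f(\operatorname{Re}\zeta)$. It is nonincreasing, because torus means of $|f|^p$ increase with each radius. We have
$$\|f\|_p^p=\int_0^\infty N_f(\delta)^pe^{-2A\delta}\,d\delta=\frac12\int_0^\infty N_f(v/2)^pe^{-Av}\,dv.\tag{2}$$

Put $\Pi(x)=\pi^{-k}\prod_{j=1}^k(x+A+j)$. The monomials form an orthogonal basis of the Bergman space of $U$, and
$$\|z^mw^l\|_{L^2(U)}^2=\|z^m\|_{L^2(\Omega)}^2\int_{\mathbb B^k}|w^l|^2(1-|w|^2)^{\alpha\cdot m+A}\,dV(w).$$
In particular $\|z^m\|^2_{L^2(U)}=\|z^m\|^2_{L^2(\Omega)}/\Pi(\alpha\cdot m)$. Summing over $l$ with the weighted kernels of the ball gives a form of Huo's kernel formula:
$$K_U\big((z,w),(z',\eta)\big)=\sum_m\frac{z^m\overline{z'^m}}{\|z^m\|_{L^2(\Omega)}^2}\,\frac{\Pi(\alpha\cdot m)}{(1-\langle w,\eta\rangle)^{\alpha\cdot m+A+k+1}}.\tag{3}$$

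### The upper bound

For $F$ on $U$ and $t\in\Omega$, put $F_w(t)=F\big(((1-|w|^2)^{\alpha_j/2}t_j)_j,w\big)$. Then
$$\|F\|_p^p=\int\|F_w\|_p^p\,d\mu(w),\qquad d\mu=(1-|w|^2)^AdV.$$
Let $F\in C_c(U)$, $G=P_UF$, $f_\eta=P_\Omega F_\eta$ and $N_\eta=N_{f_\eta}$. By (3),
$$G_w(t)=\int_{\mathbb B^k}\frac{\Pi(-\partial_\zeta)f_\eta(S_\zeta t)\big|_{\zeta=\zeta(w,\eta)}}{(1-\langle w,\eta\rangle)^{A+k+1}}\,d\mu(\eta),\qquad
\zeta(w,\eta)=\log\frac{1-\langle w,\eta\rangle}{\sqrt{(1-|w|^2)(1-|\eta|^2)}}.$$

Put $\tau=\operatorname{Re}\zeta(w,\eta)=-\frac12\log(1-|\varphi_w(\eta)|^2)\ge0$, where $\varphi_w$ is the involution of the ball exchanging $0$ and $w$. Let $d\lambda=(1-|w|^2)^{-k-1}dV$ be the invariant measure. On $\{\tau<1\}$ we have $1-|w|^2\asymp1-|\eta|^2$. By invariance, when either variable is fixed, the distribution of $\tau$ under $\lambda$ is at most $C\tau^{k-1}d\tau$ on $(0,1)$.

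Apply Cauchy's formula to $\zeta\mapsto f_\eta(S_\zeta\omega)$ on the disc with centre $\zeta(w,\eta)+\delta$ and radius $(\tau+\delta)/2$. By Minkowski's inequality, the numerator above, evaluated at $t=S_\delta\omega$, has $L^p(\nu)$ norm at most
$$C\big(1+(\tau+\delta)^{-k}\big)N_\eta\Big(\frac{\tau+\delta}2\Big).$$
Hence $N_{G_w}(\delta)\lesssim X+Y$, where
$$X=\int_{\mathbb B^k}\frac{N_\eta(\delta/2)\,d\mu(\eta)}{|1-\langle w,\eta\rangle|^{A+k+1}},\qquad
Y=\int_{\tau<1}\frac{N_\eta((\tau+\delta)/2)}{(\tau+\delta)^k}\,d\lambda(\eta).$$

The kernel $|1-\langle w,\eta\rangle|^{-A-k-1}$ defines a bounded operator on $L^p(\mu)$, by the Forelli–Rudin theorem [23, Theorem 2.10]. So (2) gives
$$\iint X^pe^{-2A\delta}\,d\delta\,d\mu(w)\lesssim\int\|f_\eta\|_p^p\,d\mu(\eta).$$

Since $\int_{\tau<1}(\tau+\delta)^{-k-p'/(2p)}d\lambda\lesssim\delta^{-p'/(2p)}$, Hölder's inequality gives
$$Y^p\lesssim\delta^{-1/2}\int_{\tau<1}(\tau+\delta)^{-k+1/2}N_\eta\Big(\frac{\tau+\delta}2\Big)^p\,d\lambda(\eta).$$
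On $\{\tau<1\}$ we have $d\mu(w)\,d\lambda(\eta)\asymp d\lambda(w)\,d\mu(\eta)$. Integrate first in $w$, and then put $v=\tau+\delta$. This yields
$$\iint Y^pe^{-2A\delta}\,d\delta\,d\mu(w)\lesssim\int\!\!\int_0^\infty N_\eta(v/2)^pe^{-Av}\Big(\int_0^v\frac{d\delta}{\sqrt{\delta v}}\Big)dv\,d\mu(\eta)\lesssim\int\|f_\eta\|_p^p\,d\mu(\eta).$$
As $\|f_\eta\|_p\le\|P_\Omega\|_p\|F_\eta\|_p$, the upper bound follows.

### The lower bound

The fibre of $U$ over $z=S_\delta\omega$ is the ball $|w|^2<1-e^{-2\delta}$. Its volume $\varpi(\delta)$ is comparable to $\min(1,\delta)^k$. Put
$$(b_1,c_1)=(k/p',\,A+1),\qquad(b_2,c_2)=(k/p,\,A+1+k/p'),$$
$$\psi_i(t)=\frac{e^{-c_it}(1-e^{-t})^{b_i-1}}{\Gamma(b_i)}.$$
For $f\in C_c(\Omega)$, define bounded functions on $U$, independent of $w$, by
$$E_if(S_\delta\omega,w)=\frac1{\varpi(\delta)}\int_0^{\min(1,\delta)}e^{2At}\psi_i(t)f(S_{\delta-t}\omega)\,dt.$$

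The quantity $\varpi(\delta)^{1/p}|E_1f|$ is at most a constant times
$$\int_0^1t^{b_1-1}|f(S_{(1-t)\delta}\omega)|\,dt\quad(\delta<1),\qquad\int_0^1t^{b_1-1}|f(S_{\delta-t}\omega)|\,dt\quad(\delta\ge1).$$
Since $\int_0^1t^{b_1-1}(1-t)^{-1/p}dt<\infty$, Minkowski's inequality gives $\|E_1f\|_{L^p(U)}\lesssim\|f\|_p$. In the same way $\|E_2g\|_{L^{p'}(U)}\lesssim\|g\|_{p'}$.

The function $E_if$ is orthogonal to $z^mw^l$ for $l\ne0$. By Fubini's theorem, $\langle E_if,z^m\rangle_U=\gamma_i(\alpha\cdot m)\langle f,z^m\rangle_\Omega$, where
$$\gamma_i(x)=\int_0^1\psi_i(t)e^{-xt}\,dt=\frac{\Gamma(x+c_i)}{\Gamma(x+c_i+b_i)}+O(e^{-x})\qquad(x\ge0).$$
Thus $\beta=\pi^k\Pi\gamma_1\gamma_2$ is positive and continuous, and $1/\beta(x)=1+O(e^{-x/2})$. The form
$$\mathcal B(f,g)=\pi^k\langle P_UE_1f,E_2g\rangle=\sum_m\beta(\alpha\cdot m)\frac{\langle f,z^m\rangle\overline{\langle g,z^m\rangle}}{\|z^m\|_{L^2(\Omega)}^2}$$
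satisfies $|\mathcal B(f,g)|\lesssim\|P_U\|_p\|f\|_p\|g\|_{p'}$.

Let $l$ run over the multi-indices in $\mathbb N_0^n$ supported on $\{j:\alpha_j>0\}$. Let $\Delta_l$ be the $l$-th Fourier projection for the rotations in those coordinates. It is a contraction on $L^p(\Omega)$, and
$$\langle P_\Omega f,g\rangle=\mathcal B(f,g)+\sum_l\Big(\frac1{\beta(\alpha\cdot l)}-1\Big)\mathcal B(\Delta_lf,g).$$
The coefficients are absolutely summable, so $\|P_\Omega\|_p\lesssim\|P_U\|_p$. ∎

## 3. Logarithmic coordinates

From now on $\Omega$ is bounded, pseudoconvex and complete Reinhardt. Put $Q=(0,\infty)^n$ and
$$B=\{x\in\mathbb R^n:(e^{-x_1},\dots,e^{-x_n})\in\Omega\}.$$
This set is open and convex, its coordinates are bounded below, and $B+\overline Q\subset B$. For $\xi\in\overline Q$ put
$$h(\xi)=\inf_{x\in B}\xi\cdot x,\qquad u_\xi(x)=\xi\cdot x-h(\xi),\qquad u_\xi(x,y)=u_\xi(x)+u_\xi(y).$$
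The function $h$ is concave and homogeneous of degree one, and $M_m=e^{-h(m)}$. Also $u_\xi(x)\ge|\xi|\operatorname{dist}(x,\partial B)$ on $B$. Write $s(x)=x_1+\dots+x_n$.

For $\xi\in Q$, fix $b_\xi\in\overline B$ with $u_\xi(b_\xi)=0$. Define the bounded convex caps and their volume by
$$C_\xi(T)=\{x\in B:u_\xi(x)<T\},\qquad \ell(\xi)=|C_\xi(1)|.$$
For $v\in\mathbb C^n$ define the norms
$$W_\xi(v)=\sup_{x,y\in C_\xi(1)}|v\cdot(x-y)|,\qquad\|v\|_\xi=\sup_{x,y\in B}\frac{|v\cdot(x-y)|}{1+u_\xi(x,y)}.$$
Let $E_\xi=\{v\in\mathbb R^n:\|v\|_\xi\le1\}$.

**Lemma 1.** Let $\xi\in Q$. The following hold with constants independent of $\xi$ and $B$.

1. $|C_\xi(T)|\le T^n\ell(\xi)$ for $T\ge1$. Hence $\int_Be^{-cu_\xi}\asymp\ell(\xi)$ for each fixed $c>0$.
2. $\frac13W_\xi\le\|\cdot\|_\xi\le2W_\xi$, and $|E_\xi|\asymp1/\ell(\xi)$.
3. If $v\in rE_\xi$ with $r\le1/8$, then $\xi+v\in Q$ and
$$-r\le h(\xi+v)-h(\xi)-v\cdot b_\xi\le0,\qquad|u_{\xi+v}-u_\xi|\le r(u_\xi+2)\ \text{ on }B.$$
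Moreover $\frac12\|\cdot\|_\xi\le\|\cdot\|_{\xi+v}\le2\|\cdot\|_\xi$.

*Proof.* Write $b=b_\xi$. For $x\in B$ and $T\ge1$, the point $b+(x-b)/T$ lies in $B$, and $u_\xi$ takes the value $u_\xi(x)/T$ there. This gives part 1.

Taking $T=1+u_\xi(x)$ gives $|v\cdot(x-b)|\le(1+u_\xi(x))W_\xi(v)$, so $\|v\|_\xi\le2W_\xi(v)$. The other inequality is immediate. The real unit ball of $W_\xi$ is the polar of $C_\xi(1)-C_\xi(1)$, so the volume estimate follows from John's ellipsoid theorem.

In part 3 we have $|v\cdot(x-b)|\le r(1+u_\xi(x))$ on $\overline B$. Taking $x=b+te_i$ and letting $t\to\infty$ gives $|v_i|\le r\xi_i$. Next,
$$h(\xi+v)-h(\xi)-v\cdot b=\inf_{x\in B}\big[u_\xi(x)+v\cdot(x-b)\big]\in[-r,0].$$
The estimate for $u_{\xi+v}$ follows. It shows that $(1+u_{\xi+v}(x,y))/(1+u_\xi(x,y))$ lies in $[1-4r,1+4r]$, which compares the norms. ∎

Put
$$L(\xi)=\int_Be^{-2\xi\cdot x}dx,\qquad \kappa(x,y,\xi)=\frac{e^{-\xi\cdot(x+y)}}{L(\xi)}.$$
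For real $\xi\notin Q$ we have $L(\xi)=\infty$ and $\kappa=0$. For $\xi\in Q$, Lemma 1 gives
$$\kappa(x,y,\xi)\asymp e^{-u_\xi(x,y)}/\ell(\xi).\tag{4}$$

In the coordinates $z_j=e^{-x_j+i\theta_j}$ we have $dV=e^{-2s(x)}dx\,d\theta$. So $f\mapsto e^{-2s(x)/p+is(\theta)}f(z)$ is an isometry of $L^p(\Omega)$ onto $L^p(B\times\mathbb T^n)$. Since $\|z^m\|_2^2=(2\pi)^nL(m+\mathbf 1)$, this isometry carries $P_\Omega$ to $T_\sigma$ with $\sigma=1-2/p$, where
$$\widehat{T_\sigma F}(x,\xi)=\int_Be^{\sigma s(x-y)}\kappa(x,y,\xi)\widehat F(y,\xi)\,dy,\qquad\xi\in\mathbb Z^n.\tag{5}$$
Hats denote Fourier coefficients in $\theta$. The adjoint of $T_\sigma$ is $T_{-\sigma}$.

## 4. Theorem B: (a) implies (b)

Assume $\|P_\Omega\|_p<\infty$ for some $p>2$, so that $\sigma>0$. Fix $\xi\in\mathbb N^n$ and put $W=W_\xi(\mathbf 1)$.

Shrink $C_\xi(1)$ by the factor $1/4$ about points of its closure where $s$ is largest and smallest. This gives subsets $V_+$ and $V_-$ of $C_\xi(1)$, each of volume $4^{-n}\ell(\xi)$, with $s(x-y)\ge W/2$ for $x\in V_+$ and $y\in V_-$. For $F=1_{V_-}(x)e^{i\xi\cdot\theta}$, (4) and (5) give $|T_\sigma F|\gtrsim e^{\sigma W/2}$ on $V_+\times\mathbb T^n$. Hence $e^{\sigma W/2}\lesssim\|P_\Omega\|_p$, and therefore
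$$\sup_{\xi\in\mathbb N^n}\|\mathbf 1\|_\xi<\infty.$$

Choose $d\in(0,1/4)$ with $2d\|\mathbf 1\|_\xi\le1/8$ for all $\xi\in\mathbb N^n$. For $m\in\mathbb N_0^n$ let $g_m(t)=h(m+t\mathbf 1)$. This function is concave and continuous on $[0,\infty)$. Let $g_m'$ be its right derivative.

Let $j\in\mathbb N$. By Lemma 1(3) at $\xi=m+j\mathbf 1$, the function $g_m$ minus a suitable affine function takes values in $[-1,0]$ on $[j-2d,j+2d]$. Concavity then gives $g_m'(j-d)-g_m'(j+d)\le2/d$.

By homogeneity, $g_m'(t)=g_{qm}'(qt)$ for $q\in\mathbb N$. So $g_m'$ decreases by at most $2/d$ on every interval $\big(\frac{j-d}q,\frac{j+d}q\big)$ with $j,q\in\mathbb N$. By Dirichlet's approximation theorem, finitely many of these intervals cover $[1,2]$. Hence $g_m'(1)-g_m'(2)\le C$, uniformly in $m$.

Applying this to $2^im$ gives $g_m'(2^{-i})-g_m'(2^{1-i})\le C$ for all $i\ge0$. Therefore
$$\log\frac{M_mM_{m+2\cdot\mathbf 1}}{M_{m+\mathbf 1}^2}=\int_0^1\big(g_m'(t)-g_m'(t+1)\big)dt\le C\int_0^1\Big(2+\log_2\frac1t\Big)dt.$$
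Thus $\Theta(\Omega)<\infty$. ∎

## 5. Theorem B: (b) implies (c) and (d)

Assume $\Theta=\Theta(\Omega)<\infty$. For $\xi\in\mathbb N^n$ and $x,y\in B$, add the inequalities $(\xi-\mathbf 1)\cdot x\ge h(\xi-\mathbf 1)$ and $(\xi+\mathbf 1)\cdot y\ge h(\xi+\mathbf 1)$. By symmetry in $x$ and $y$, we obtain
$$|s(x-y)|\le u_\xi(x,y)+\log\Theta\qquad(\xi\in\mathbb N^n).\tag{6}$$
We shall control $T_\sigma$ by the positive operator $H$ on $B$ with kernel
$$H(x,y)=\int_Qe^{-u_\xi(x,y)}\,d\xi.$$

### 5.1. Two pointwise estimates

**Lemma 2.** Let $|\sigma|<1$. There is $C=C(n,\sigma,\Theta)$ such that, with norms taken over $\mathbb T^n$,
$$\|T_\sigma F(x,\cdot)\|_q\le C\int_BH(x,y)\|F(y,\cdot)\|_q\,dy\qquad(1\le q\le\infty),\tag{7}$$
$$\|T_\sigma F(x,\cdot)\|_2^2\le C\int_BH(x,y)\|F(y,\cdot)\|_2^2\,dy.\tag{8}$$

*Proof.* Put $c=(1-|\sigma|)/4$. Fix $0<r\le1/16$ with $3r\le2c$, small enough in terms of $n$ for Step 3 below. By Lemma 1(2) and (3),
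$$\frac{e^{-2cu_\xi(x,y)}}{\ell(\xi)}\lesssim\int_{\xi+\frac r8E_\xi}e^{-cu_{\xi'}(x,y)}\,d\xi'.\tag{9}$$
The integral of the same integrand over all of $Q$ equals $c^{-n}H(x,y)$.

*Step 1: proof of (8).* By (4) and (6), the kernel in (5) is $\lesssim e^{-4cu_\xi(x,y)}/\ell(\xi)$. The Cauchy–Schwarz inequality, Lemma 1(1) and (9) give
$$|\widehat{T_\sigma F}(x,\xi)|^2\lesssim\int_B\frac{e^{-2cu_\xi(x,y)}}{\ell(\xi)}|\widehat F(y,\xi)|^2dy\lesssim\int_BH(x,y)|\widehat F(y,\xi)|^2dy.$$
Summing over $\xi$ proves (8).

*Step 2: a partition of unity.* Choose a maximal set $\Xi\subset\mathbb N^n$ for which the sets $\xi+\frac r8E_\xi$, $\xi\in\Xi$, are disjoint. If $\xi+2rE_\xi$ meets $\xi'+2rE_{\xi'}$, the norms at $\xi$ and $\xi'$ differ by a factor of at most $4$, by Lemma 1(3). Maximality therefore shows that the sets $\xi+rE_\xi$, $\xi\in\Xi$, cover $\mathbb N^n$. Comparing volumes shows that each set $\xi+2rE_\xi$, $\xi\in\Xi$, meets at most $C_n$ of the others.

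By John's theorem, each $\xi$ has *adapted coordinates*: affine coordinates centred at $\xi$ in which $\xi+E_\xi$ lies between the balls of radii $1$ and $\sqrt n$. Choose smooth $\psi_\xi$, equal to $1$ on $\xi+rE_\xi$ and supported in $\xi+2rE_\xi$, with uniform derivative bounds in these coordinates. Enumerate $\Xi$ and put
$$\chi_\xi=\psi_\xi\prod_{\xi'\text{ before }\xi}(1-\psi_{\xi'}).$$
Then $\sum_{\xi\in\Xi}\chi_\xi=1$ on $\mathbb N^n$ and $\operatorname{supp}\chi_\xi\subset Q$. Only boundedly many factors matter, and their norms are comparable. So the $\chi_\xi$ also have uniform derivative bounds in adapted coordinates.

*Step 3: smoothness of $\kappa$ on each piece.* For $v\in\mathbb C^n$ with $\|v\|_\xi\le3r$, and $b=b_\xi$, we have
$$\kappa(x,y,\xi+v)=\frac{e^{-u_\xi(x,y)-v\cdot(x-b)-v\cdot(y-b)}}{\int_Be^{-2u_\xi(t)-2v\cdot(t-b)}\,dt}.$$
At $v=0$ the denominator is at least $e^{-2}\ell(\xi)$. It differs from that value by at most
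$$\int_Be^{-2u_\xi}\big(e^{6r(1+u_\xi)}-1\big)\le C_nr\,\ell(\xi).$$
For small $r$, the function $v\mapsto\kappa(x,y,\xi+v)$ is thus holomorphic on this ball and bounded by $Ce^{-(1-3r)u_\xi(x,y)}/\ell(\xi)$. By Cauchy's estimates, the derivatives of $a=\chi_\xi\,\kappa(x,y,\cdot)$ of order at most $n+1$ obey a bound of the same form in adapted coordinates.

*Step 4: proof of (7).* By Poisson summation, the $L^1(\mathbb T^n)$ norm of $\sum_{\xi'\in\mathbb Z^n}a(\xi')e^{i\xi'\cdot\theta}$ is at most the $L^1(\mathbb R^n)$ norm of $\int a(\xi')e^{i\xi'\cdot\theta}d\xi'$. The latter norm is unchanged by affine changes of the variable $\xi'$. By Step 3 it is $\lesssim e^{-(1-3r)u_\xi(x,y)}/\ell(\xi)$.

Sum over $\Xi$, using (6) and then (9) with disjointness:
$$e^{\sigma s(x-y)}\int_{\mathbb T^n}\Big|\sum_{\xi\in\mathbb N^n}\kappa(x,y,\xi)e^{i\xi\cdot\theta}\Big|\,d\theta\lesssim\sum_{\xi\in\Xi}\frac{e^{-2cu_\xi(x,y)}}{\ell(\xi)}\lesssim H(x,y).$$
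Young's and Minkowski's inequalities now give (7). ∎

### 5.2. All dimensions

**Lemma 3.** The operator $H$ is bounded on $L^2(B)$, with norm at most $(2\pi)^n$.

*Proof.* We have $H=\mathcal L^*\mathcal L$, where $\mathcal Lf(\xi)=\int_Bfe^{-u_\xi}dx$ for $\xi\in Q$. It suffices to bound $\|\mathcal Lf\|_2$ for real $f\in C_c^\infty(B)$. Since $u_\xi\gtrsim|\xi|$ on the support of $f$, the function
$$\Psi(\lambda)=\int_Q\Big(\int_Bf(x)e^{-\lambda u_\xi(x)}dx\Big)^2d\xi$$
is holomorphic for $\operatorname{Re}\lambda>0$. Homogeneity gives $\Psi(\lambda)=\lambda^{-n}\Psi(1)$ for $\lambda>0$, hence throughout this half-plane.

Let $\lambda=\epsilon+i$ with $\epsilon\downarrow0$. Integration by parts in $x$ bounds the inner integral by $C_N(1+|\xi|)^{-N}$ for every $N$, uniformly in $\epsilon$. Dominated convergence and Plancherel's theorem give
$$\|\mathcal Lf\|_2^2=\Psi(1)\le\int_Q\Big|\int_Bf(x)e^{-i\xi\cdot x}dx\Big|^2d\xi\le(2\pi)^n\|f\|_2^2.\qquad∎$$

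*Proof of (b) ⇒ (c).* By (7) and Lemma 3, $T_{-1/3}$ is bounded on $L^2(B;L^1(\mathbb T^n))$. By (8) and Lemma 3, $T_{1/3}$ is bounded on $L^4(B;L^2(\mathbb T^n))$. Its adjoint $T_{-1/3}$ is then bounded on $L^{4/3}(B;L^2(\mathbb T^n))$. Since
$$\tfrac13\big(\tfrac12,1\big)+\tfrac23\big(\tfrac34,\tfrac12\big)=\big(\tfrac23,\tfrac23\big),$$
the Riesz–Thorin theorem for mixed norms [7] shows that $T_{-1/3}$ is bounded on $L^{3/2}(B\times\mathbb T^n)$. For $p=3/2$ we have $1-2/p=-1/3$, so $3/2\in I(\Omega)$. This proves (c). ∎

### 5.3. Dimension two

By (7) with $q=p$, the next lemma gives (b) ⇒ (d). Since (c) and (d) trivially imply (a), it completes the proof of Theorem B.

**Lemma 4.** If $n=2$, then $H$ is bounded on $L^p(B)$ for $1<p<\infty$.

*Proof.* For $x\in B$ let
$$D_x=\{\xi\in\overline Q:u_\xi(x)\le1\}=\{\xi\in\mathbb R^2:\xi\cdot(x-y)\le1\text{ for all }y\in B\}.$$
This is a compact convex set. Put $\Phi(x)=|D_x|>0$. We prove that, for $0<\epsilon<1/2$,
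$$\int_Be^{-u_\xi(y)}\Phi(y)^\epsilon dy\lesssim\ell(\xi)^{1-\epsilon},\qquad\int_Qe^{-u_\xi(x)}\ell(\xi)^{1-\epsilon}d\xi\lesssim\Phi(x)^\epsilon.\tag{10}$$
Together these give $H\Phi^\epsilon\lesssim\Phi^\epsilon$ for all small $\epsilon$. Since $H$ is symmetric, Schur's test [13, Lemma 3.1] then proves the lemma.

*The first inequality.* Let $K\subset B$ be bounded, open and convex. For $y\in K$ we have $\Phi(y)\le|(y-K)^\circ|$, where $^\circ$ denotes the polar. We claim that
$$\int_K|(y-K)^\circ|^\epsilon dy\le C_\epsilon|K|^{1-\epsilon}.$$
The claim is affinely invariant, so by John's theorem we may assume that $K$ lies between the discs of radii $1$ and $2$ about $0$. If $y\in t\,\partial K$ with $t<1$, then $\overline K$ contains the disc of radius $1-t$ about $y$. Hence $|(y-K)^\circ|\le\pi(1-t)^{-2}$, and the claim follows because $2\epsilon<1$.

Apply the claim to $K=C_\xi(T)$ for $T\in\mathbb N$. By Lemma 1(1), the first integral in (10) is $\lesssim\sum_Te^{-T}(T^2\ell(\xi))^{1-\epsilon}\lesssim\ell(\xi)^{1-\epsilon}$.

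*The second inequality.* Fix $x$, and write $D=D_x$ and $\Phi=\Phi(x)$. For $0<a<\Phi$, let $\gamma(a)\in Q\cap\partial D$ be the point such that the chord $[0,\gamma(a)]$ cuts off area $a$ on the side of the first axis. In the coordinates $\xi=t\gamma(a)$ on $Q$ we have $u_\xi(x)=t$ and $d\xi=2t\,dt\,da$. We claim that
$$\ell(\gamma(a)/2)\le256/\mu,\qquad\mu=\min(a,\Phi-a).\tag{11}$$

To prove this, we first find a parallelogram $R$ centred at $0$ with $|R|\ge\mu/8$ and $\gamma/2+R\subset D$, where $\gamma=\gamma(a)$. Use area-preserving linear coordinates in which $\gamma=(1,0)$. Then $D$ meets the horizontal axis exactly in $[0,\gamma]$. After a reflection, assume that $D$ extends to depth $d>0$ below the axis and at least to height $d$ above it.

The length of the horizontal chords of $D$ is a nonnegative concave function of the height, equal to $1$ at height $0$. It is therefore at most $2$ below the axis, and so $\mu\le2d$.

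Choose $q_\pm\in D$ at heights $\pm d$. Their midpoint is $(c,0)$ with $0\le c\le1$. Put $e=(q_+-q_-)/2$ and $c'=(2-c)/3\in[\frac13,\frac23]$. For $|t_1|,|t_2|\le1$,
$$\frac\gamma2+\frac{t_1e+t_2\gamma}4=\frac14\big((c,0)+t_1e\big)+\frac34\Big(c'+\frac{t_2}3,\,0\Big)\in D.$$
This gives $R$, of area $d/4\ge\mu/8$.

Return to the original coordinates. Let $\xi=\gamma/2$, $v\in R$ and $y\in C_\xi(1)$. Since $\xi\pm v\in D$,
$$|v\cdot(y-x)|\le1+\xi\cdot(y-x)\le1+u_\xi(y)\le2.$$
So $C_\xi(1)-x\subset2R^\circ$. As $|R^\circ|=8/|R|$, this proves (11).

By (11) and Lemma 1(1), $\ell(t\gamma(a))=|C_{\gamma/2}(1/(2t))|\lesssim\max(1,t^{-2})/\mu$. The second integral in (10) is therefore at most a constant times
$$\int_0^\infty e^{-t}\max(1,t^{-2})^{1-\epsilon}\,t\,dt\int_0^\Phi\min(a,\Phi-a)^{\epsilon-1}da\lesssim\Phi^\epsilon.\qquad∎$$

### 5.4. Proof of Corollary C

A convex Reinhardt domain is complete and pseudoconvex. Let $\xi\in\mathbb N^n$, and let $r$ maximize $t^\xi$ on the convex set $\overline\Omega\cap[0,\infty)^n$. For $t$ in this set put $y_i=t_i/r_i$. The first-order condition at $r$ gives $\sum\xi_i(y_i-1)\le0$. Hence, for $a\in\mathbb N_0^n$,
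$$t^a\le r^a\prod_iy_i^{a_i}e^{-\xi_i(y_i-1)}\le r^a\prod_i(a_i/\xi_i)^{a_i}e^{\xi_i-a_i},$$
with $0^0=1$. Taking $a=\xi\pm\mathbf 1$ and multiplying gives
$$\frac{M_{\xi-\mathbf 1}M_{\xi+\mathbf 1}}{M_\xi^2}\le\prod_i\Big(1-\frac1{\xi_i}\Big)^{\xi_i-1}\Big(1+\frac1{\xi_i}\Big)^{\xi_i+1}\le4^n.$$
Now apply Theorems A and B. ∎

## 6. Proof of Theorem D

### Part 1

The defining polynomial is plurisubharmonic, and its radial derivative is positive on the boundary. Take $m=(0,1,N)$ with $N$ large. Since $|z_1|^2|z_2|^4<1-|z_3|^2$ on the domain,
$$M_{m+\mathbf 1}^2\le\max_{0\le t\le1}(1-t)t^{N+1}\le N^{-1}.$$
The points
$$\big(0,\ N^{-1/8},\ \sqrt{1-3/N}\big),\qquad\big(N^{-1/8},\ N^{-3/16},\ \sqrt{1-3/N}\big)$$
lie in the domain. They give $M_m\gtrsim N^{-1/8}$ and $M_{m+2\cdot\mathbf 1}\gtrsim N^{-13/16}$. Thus $\Theta\gtrsim N^{1/16}$ for all large $N$, and Theorem B gives $I=\{2\}$. ∎

### Part 2

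Choose a smooth convex function $\chi$ that vanishes on $(-\infty,0]$ and satisfies $\chi''(t)>0$ and $t-1\le\chi(t)\le t$ for $t>0$. For example, let $\chi''$ be a smooth probability density that is positive exactly on $(0,\infty)$ and has mean at most $1$. Put $r_j=1/j!$ and
$$\phi(z)=\sum_{j\ge1}\frac2{N_j}\,\chi\Big(\log\frac{|z|}{r_j}\Big),\qquad\Omega=\{z\in\mathbb C^2:\phi(z_1)+|z_2|^2<1\}.$$
Each summand vanishes near $0$ and is smooth on $\mathbb C$. Choose integers $N_j\ge j!$ increasing so fast that the series converges in $C^\infty_{\rm loc}(\mathbb C)$, and the terms after the $j$-th sum to at most $1/N_j$ on $|z|\le1$.

The function $\phi$ is smooth and radial, vanishes at $0$, and tends to infinity. For $z\ne0$ it has positive radial derivative and positive Laplacian. So $\Omega$ is smooth, bounded, pseudoconvex and complete Reinhardt, and it is strongly pseudoconvex where $z_1\ne0$.

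Take $m=(0,N_j)$, so that $M_m=1$. On $\Omega$ we have
$$|z_2|^{N_j}\le e^{-N_j\phi(z_1)/2}\le e\,r_j/|z_1|,$$
and hence $M_{m+\mathbf 1}\le e\,r_j$.

At $|z_1|=r_{j-1}=jr_j$ the first $j-1$ terms of $\phi$ vanish, so $\phi\le(2\log j+1)/N_j$ there. For large $j$,
$$M_{m+2\cdot\mathbf 1}\ge(jr_j)^2\Big(1-\frac{2\log j+1}{N_j}\Big)^{(N_j+2)/2}\gtrsim j\,r_j^2.$$
Thus $\Theta=\infty$, and Theorem B gives $I=\{2\}$. ∎

### Part 3

Write $y=(y',y_n)$. Let $\Lambda=\{y_n>|y'|\}$ be the light cone, and let $P_\Lambda$ be the Bergman projection of the tube $\Lambda+i\mathbb R^n$. We construct a domain that has this tube as a scaling limit.

*Step 1: the cone.* The operator $P_\Lambda$ is unbounded on $L^p$ for $p\ge\frac{3n-2}{n-2}=3+\frac4{n-2}$. This obstruction is due to Békollé and Bonami [4], and we recall the argument.

Let $e=(0,\dots,0,1)$ and $\Delta(z)=z_n^2-\sum_{i<n}z_i^2$. The kernel function at $e$ is $c\,\Delta(z+e)^{-n}$. It is the projection of a radial bump function centred at $e$. By Lorentz and dilation invariance,
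$$\int_{\mathbb R^n}|\Delta(y+e+i\theta)|^{-nq}d\theta=c_q\,\Delta(y+e)^{n/2-nq},\qquad c_q\in(0,\infty].$$
On $\{0<y_n-|y'|<1,\ y_n>2\}$ we have $\Delta(y+e)\asymp y_n$. The integral over this set is at least a constant times $\int_2^\infty t^{3n/2-nq-2}dt$, which diverges for $q\le\frac{3n-2}{2n}$. So $P_\Lambda$ is unbounded on these $L^q$, and duality gives the assertion.

*Step 2: the domain.* Put $d=n-1\ge2$. For $t\in\mathbb R^d$ and $j\ge1$ let
$$q_j(t)=\sum_{i=1}^d(t_i-1)+\big(16^{-j}+|t-\mathbf 1|^2\big)^{1/2}.$$
This function is smooth and convex, with $0\le\partial_iq_j\le2$ and $q_j(0)<-1/2$. Hence $q_j(t)\le-1/4$ when all $t_i\ge0$ and $\sum t_i\le1/8$.

Let $\chi$ now be smooth and convex, with $\chi=0$ on $(-\infty,-1/4]$ and $\chi'(0)=1$. Put $\rho_j=(16d)^{-j}$ and
$$\phi(t)=\sum_{j\ge1}\epsilon_j\,\chi\big(q_j(t/\rho_j)\big),\qquad\Omega=\{\phi(|z_1|^2,\dots,|z_d|^2)+|z_n|^2<1\}.$$
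Choose $0<\epsilon_j\le4^{-j}$ decreasing so fast that the series converges in $C^\infty_{\rm loc}$, and the terms after the $j$-th sum to at most $4^{-j}\epsilon_j$ on $[0,1]^d$.

The function $\phi$ is convex and nondecreasing in each variable. It vanishes at $0$ and tends to infinity in the positive orthant. So $\Omega$ is a smooth bounded convex Reinhardt domain.

Let $y'$ stay in a bounded set, and put $t_i=\rho_j\exp(-2^{1-j}y_i)$. For large $j$ we have $t_i\le2\rho_j$, so the first $j-1$ terms of $\phi(t)$ vanish. Taylor expansion gives
$$-\tfrac12\log(1-\phi(t))=\epsilon_j\Big[\tfrac12\chi(0)+2^{-j}\Big(|y'|-\sum_{i\le d}y_i\Big)+O(4^{-j})\Big].$$
Define
$$x^j=\big(-\tfrac12\log\rho_j,\dots,-\tfrac12\log\rho_j,\ \tfrac12\epsilon_j\chi(0)\big),\qquad A_jy=2^{-j}\Big(y',\ \epsilon_j\Big(y_n-\sum_{i\le d}y_i\Big)\Big).$$
Then $A_j$ is invertible and $\|A_j\|\to0$. On each bounded set, the convex set $B_j=\{y:x^j+A_jy\in B\}$ is given for large $j$ by $y_n>|y'|+O(2^{-j})$.

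*Step 3: convergence of the symbols.* Put $L_j(\eta)=\int_{B_j}e^{-2\eta\cdot y}dy$, and define $L_\Lambda$ in the same way. We claim that $1/L_j\to1/L_\Lambda$ locally uniformly on $\mathbb R^n$, with continuous limit. It suffices to show that $L_j(\eta_j)\to L_\Lambda(\eta)$ whenever $\eta_j\to\eta$.

If $\eta\notin\Lambda$, then $L_\Lambda(\eta)=\infty$ and Fatou's lemma applies.

If $\eta\in\Lambda$, choose $R$ such that $\eta\cdot(y-e)\ge2$ for $y\in\overline\Lambda$ with $|y-e|=R$. For large $j$ we have $e\in B_j$, and $\eta_j\cdot(y-e)\ge1$ for $y\in B_j$ with $|y-e|=R$. By convexity, $\eta_j\cdot(y-e)\ge|y-e|/R$ for all $y\in B_j$ with $|y-e|\ge R$. Dominated convergence proves the claim.

*Step 4: passage to the limit.* Suppose $\|P_\Omega\|_p<\infty$. Take $a,b\in C_c^\infty(\Lambda\times\mathbb R^n)$. Put $f(y,\theta)=\int a(y,\eta)e^{i\eta\cdot\theta}d\eta$, and define $g$ from $b$ in the same way. With $J_j=|\det A_j|$ and $j$ large, define $F_j$ on $B\times\mathbb T^n$ by
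$$F_j(x^j+A_jy,\theta)=\sum_{l\in\mathbb Z^n}f\big(y,A_j^{-1}(\theta+2\pi l)\big)=J_j\sum_{\xi\in\mathbb Z^n}a(y,A_j^T\xi)e^{i\xi\cdot\theta}.$$
The second equality is Poisson summation. Define $G_j$ from $g$ in the same way.

The functions $f$ and $g$ are Schwartz in $\theta$, and the length of the shortest nonzero vector of $A_j^{-1}\mathbb Z^n$ tends to infinity. Therefore
$$J_j^{-2/p}\|F_j\|_p\to\|f\|_p,\qquad J_j^{-2/p'}\|G_j\|_{p'}\to\|g\|_{p'}.$$
Since $L(\xi)=J_je^{-2\xi\cdot x^j}L_j(A_j^T\xi)$, formula (5) with $\sigma=1-2/p$ gives
$$J_j^{-2}\langle T_\sigma F_j,G_j\rangle=(2\pi)^nJ_j\sum_{\eta\in A_j^T\mathbb Z^n}\iint e^{\sigma s(A_j(y-\tilde y))}\,\frac{e^{-\eta\cdot(y+\tilde y)}}{L_j(\eta)}\,a(\tilde y,\eta)\overline{b(y,\eta)}\,d\tilde y\,dy.$$
By Step 3, these Riemann sums converge to
$$(2\pi)^n\iiint\frac{e^{-\eta\cdot(y+\tilde y)}}{L_\Lambda(\eta)}\,a(\tilde y,\eta)\overline{b(y,\eta)}\,d\tilde y\,dy\,d\eta=\langle P_\Lambda f,g\rangle.$$
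The last equality is the Paley–Wiener formula for the Bergman projection of a tube, in the complex coordinate $y-i\theta$.

Hence $|\langle P_\Lambda f,g\rangle|\le\|P_\Omega\|_p\|f\|_p\|g\|_{p'}$. Such functions are dense in $L^2\cap L^p$ and in $L^2\cap L^{p'}$, so $P_\Lambda$ is bounded on $L^p$. Step 1 then forces $p<3+\frac4{n-2}$. ∎

## References

1. K. Bampouras, *Helson inequality, Hankel operators, and weak factorization on Paley–Wiener spaces of convex domains*, arXiv:2609.10730.
2. D. Barrett, *Irregularity of the Bergman projection on a smooth bounded domain in $\mathbb C^2$*, Ann. of Math. 119 (1984).
3. D. Barrett, S. Şahutoğlu, *Irregularity of the Bergman projection on worm domains in $\mathbb C^n$*, Michigan Math. J. 61 (2012).
4. D. Békollé, A. Bonami, *Estimates for the Bergman and Szegő projections in two symmetric domains of $\mathbb C^n$*, Colloq. Math. 68 (1995).
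5. D. Békollé, A. Bonami, M. Peloso, F. Ricci, *Boundedness of Bergman projections on tube domains over light cones*, Math. Z. 237 (2001).
6. C. Bender, D. Chakrabarti, L. Edholm, M. Mainkar, *$L^p$-regularity of the Bergman projection on quotient domains*, arXiv:2004.02598.
7. A. Benedek, R. Panzone, *The spaces $L^p$, with mixed norm*, Duke Math. J. 28 (1961).
8. D. Chakrabarti, A. Monguzzi, *The $L^p$-regularity problem for the Bergman projection of two-dimensional Rudin ball quotients*, arXiv:2601.23074.
9. P. Charpentier, Y. Dupain, *Estimates for the Bergman and Szegő projections for pseudoconvex domains of finite type with locally diagonalizable Levi form*, Publ. Mat. 50 (2006).
10. M. Dostanić, *Unboundedness of the Bergman projections on $L^p$ spaces with exponential weights*, Proc. Edinb. Math. Soc. 47 (2004).
11. L. Edholm, J. McNeal, *Bergman subspaces and subkernels: degenerate $L^p$ mapping and zeroes*, arXiv:1605.06223.
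12. L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer.
13. Z. Huo, *$L^p$ estimates for the Bergman projection on some Reinhardt domains*, Proc. Amer. Math. Soc. 146 (2018); arXiv:1710.02449.
14. L. Lanzani, E. M. Stein, *The Bergman projection in $L^p$ for domains with minimal smoothness*, arXiv:1201.4148.
15. Y. Li, Z. Wang, *Strong and weak-type estimates for radial weighted Bergman projections*, arXiv:2607.10742.
16. J. McNeal, *The Bergman projection as a singular integral operator*, J. Geom. Anal. 4 (1994).
17. J. McNeal, E. M. Stein, *Mapping properties of the Bergman projection on convex domains of finite type*, Duke Math. J. 73 (1994).
18. A. Nagel, J.-P. Rosay, E. M. Stein, S. Wainger, *Estimates for the Bergman and Szegő kernels in $\mathbb C^2$*, Ann. of Math. 129 (1989).
19. J. Á. Peláez, J. Rättyä, *Bergman projection induced by radial weight*, arXiv:1902.09837.
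20. D. H. Phong, E. M. Stein, *Estimates for the Bergman and Szegő projections on strongly pseudoconvex domains*, Duke Math. J. 44 (1977).
21. Y. Zeytuncu, *$L^p$ regularity of weighted Bergman projections*, Trans. Amer. Math. Soc. 365 (2013).
22. Y. Zeytuncu, *A survey of the $L^p$ regularity of the Bergman projection*, arXiv:2005.08311.
23. K. Zhu, *Spaces of Holomorphic Functions in the Unit Ball*, Springer, 2005.
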